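\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\usepackage{mathptmx}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\interior}{\mathrm{int}}

\begin{document}
\title{Hyperbolic volume and Heegaard distance}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The least volume of a closed hyperbolic $3$--manifold with a Heegaard splitting of genus $g$ and distance at least $n$ is comparable to $gn$, once $n$ exceeds an absolute constant.
\end{abstract}

\maketitle

\section{Introduction}

Let $M=H_-\cup_S H_+$ be a Heegaard splitting of genus $g\geqslant 2$ of a closed orientable $3$--manifold.
The essential curves in $S$ that bound disks in $H_\pm$, called \emph{meridians}, form a set $\cD_\pm$ of vertices of the curve complex $\cC(S)$.
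The \emph{distance} of the splitting is $d=d_\cC(\cD_-,\cD_+)$, measured in the $1$--skeleton.

Hempel introduced this invariant in \cite{Hem}. By his work and geometrization, $M$ is hyperbolic when $d\geqslant 3$.
A basic problem is to estimate the geometry of $M$ from the splitting, with control on the dependence on $g$.
Brock and Souto announced that, for fixed $g$, the volume is comparable to a distance in the pants graph, see \cite{Sou}. Their constants depend on $g$ in an unspecified way.
The best lower bound we know that is uniform in $g$ is $\vol(M)\geqslant c\min\{g,d\}$. It follows from a theorem of Scharlemann and Tomova \cite{ST} and the J{\o}rgensen--Thurston bound on Heegaard genus.

Let $v(g,n)$ be the infimum of the volumes of the closed orientable hyperbolic $3$--manifolds that have a splitting of genus $g$ and distance at least $n$.
Throughout, the constants implied by $\asymp$ and $O(\cdot)$ are absolute.

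\begin{theorem}\label{T:main}
There is a constant $C$ such that every Heegaard splitting of genus $g$ of a closed orientable hyperbolic $3$--manifold $M$ has distance
\[
d\leqslant C\left(1+\frac{\vol(M)}{g}\right).
\]
This is sharp in both parameters: there is an $n_0$ such that, for all $g\geqslant 2$ and $n\geqslant n_0$,
\[
v(g,n)\asymp gn .
\]
\end{theorem}

\noindent
It follows that closed congruence arithmetic $3$--manifolds have uniformly bounded Heegaard distance, see Proposition \ref{P:cheeger}.
It also follows that the mapping torus of a pseudo-Anosov map $f$ has volume at least $cg\,\ell_\cC(f)$, where $\ell_\cC$ is asymptotic translation length on $\cC(S)$, and the factor $g$ is optimal, see Proposition \ref{P:tori}.
For fixed $g$ such a bound comes from Brock's theorem \cite{Bro}, made effective in \cite{ATW}; see \cite{HT} for a related result on pseudo-Anosov flows.
The effective lower bounds of Futer and Schleimer \cite{FS} for cusp area, and of Aougab, Patel, and Taylor \cite{APT} for electric distance, lose a power of $|\chi(S)|$. Our bound for volume gains one.

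The method comes from the paper \cite{GHKL} of Gadre, Hironaka, Kent, and Leininger on the systole map.
They cut a path in Teichm\"uller space into pieces so short that an Euler characteristic count prevents the systoles at the two ends from filling, and they observe that the pieces may be taken longer as $g$ grows.
We apply this to the path of graphs that a triangulation of the thick part of $M$ cuts out on the surfaces of a sweepout.
A graph that fills $S$ can lose $2g-3$ edges and still contain a curve near any given one of its curves, and we show that only $O(\vol(M))$ losses matter.
The examples showing sharpness are built from the pseudo-Anosov maps of \cite{GHKL}.

We count losses using Gabai's thin position \cite{Gab}, applied to a $1$--skeleton as by Thompson \cite{Tho}.
Bounding distance by counting saddles goes back to Hartshorn \cite{Har} and to Bachman and Schleimer \cite{BS}.
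Schleimer \cite{Sch} used the interval bundles between normal disks to bound the distance of splittings of large genus.
Lackenby and Purcell \cite{LP} carried spines past such bundles to estimate the triangulation complexity of fibered manifolds, with constants depending on the fiber.

\section{Graphs on surfaces.}

A subset of $S$ is \emph{trivial} if the fundamental group of each component has trivial image in $\pi_1(S)$, and is \emph{cyclic} if each image is trivial or infinite cyclic.

Given a compact subsurface $U$, discard its trivial components, fill in the disks bounded by inessential boundary curves of the others, and let $e(U)$ be minus the Euler characteristic of the result.
We define $e$ for graphs and their complements using regular neighborhoods.
Then $e(S)=2g-2$, and $e(U)=0$ exactly when $U$ is cyclic.
Cutting $U$ along a simple closed curve does not change $e$.
Deleting an edge from a graph lowers $e$ by at most one. Indeed, a component whose image is free of rank $r\geqslant 1$ contributes $r-1$, the group $\pi_1(S)$ needs $2g$ generators, and restoring an edge either adds one generator or joins two components.

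For a finite graph $G\subset S$, let $Z(G)$ be the set of vertices of $\cC(S)$ represented by simple cycles of $G$. It is empty exactly when $G$ is trivial.
We say that $G$ \emph{fills} if $S-G$ is trivial. In that case one component of $G$ cuts $S$ into disks.
If $G$ does not fill, then $Z(G)$ has diameter at most $2$.
We say that $G$ is \emph{ample} if $S-G$ is cyclic. In that case $e(G)=2g-2$.

\begin{lemma}\label{L:survivor}
Let $G$ be ample, let $\alpha\in Z(G)$, and let $E$ be a set of at most $2g-3$ edges of $G$.
Then some noncyclic component of $G-E$ contains an essential simple cycle $\beta$ with $d_\cC(\alpha,\beta)\leqslant 4$.
\end{lemma}

\begin{proof}
Since $e(G-E)\geqslant 1$, there is a noncyclic component. This suffices if $G$ does not fill.

If $G$ fills, we may assume that it is connected and cuts $S$ into disks.
Choose a spanning tree $T$ containing all but one edge of $\alpha$, and add $2g$ edges to $T$ to obtain a subgraph $\Sigma$ whose complement is one disk.
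Let $\omega$ be a simple closed curve that crosses $\Sigma$ exactly once, in an edge outside $T$. It is essential.
The remaining edge of $\alpha$ either lies in $\Sigma$ or is a chord of the disk, so $i(\alpha,\omega)\leqslant 1$.

We have $\chi(\Sigma-E)\leqslant 1-2g+|E|<0$, and $H_1(\Sigma)$ injects into $H_1(S)$.
So $\Sigma-E$ has a noncyclic component, and any simple cycle $\beta$ in it is essential and has $i(\beta,\omega)\leqslant 1$.
Curves meeting at most once have distance at most $2$, so $d_\cC(\alpha,\beta)\leqslant 4$.
\end{proof}

\begin{lemma}\label{L:batch}
Let $G$ and $G'$ be graphs in $S$ with $Z(G')\neq\emptyset$, and let $\alpha\in Z(G)$.
\begin{enumerate}
\item If $G'$ is obtained from $G$ by deleting $k$ edges, then $d_\cC(\alpha,Z(G'))\leqslant 4+8k/g$.
\item If $G$ and $G'$ agree outside a disk, and each meets the disk in at most four disjoint arcs, then $d_\cC(\alpha,Z(G'))=O(1)$.
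\end{enumerate}
Moreover, any two essential curves satisfy $d_\cC(\alpha,\beta)\leqslant 4+8\,i(\alpha,\beta)/g$.
\end{lemma}

\begin{proof}
For (1), delete the edges in batches of $2g-3\geqslant g/2$.
While the current graph fills, apply Lemma \ref{L:survivor}. If it does not fill, the current curve is within $2$ of every curve in $Z(G')$.
For (2), draw the arcs as straight chords and apply (1) to $G\cup G'$.
For the last statement, apply (1) to $\alpha\cup\beta$, deleting the edges of $\alpha$.
\end{proof}

\begin{lemma}\label{L:involution}
Let $\iota$ be an automorphism of a graph $X\subset S$ that reverses the cyclic order of the edges at every vertex.
If $\iota\colon X\to S$ is homotopic to the inclusion, then $X$ is cyclic.
\end{lemma}

\begin{proof}
Extend $\iota$ to an orientation reversing homeomorphism of a regular neighborhood $U$ of $X$.
Lifting the homotopy gives an equivariant orientation reversing homeomorphism $\widetilde\iota$ of the preimage $\widetilde U\subset\mathbb H^2$ that moves points a bounded distance.
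A noncyclic subgroup of $\pi_1(S)$ contains two elements whose axes cross.
So if $X$ is not cyclic, then $\widetilde U$ contains two quasigeodesic lines with linked endpoints.
Their algebraic intersection number is $\pm1$ and is determined by the endpoints.
But $\widetilde\iota$ preserves the endpoints and changes the sign.
\end{proof}

\section{Sweepouts.}

In this section and the next we fix a splitting of distance $d\geqslant 3$, so that it is strongly irreducible and $M$ is hyperbolic.
We also fix a simplicial triangulation of the exterior of a link in $M$. Let $K$ be its $2$--skeleton and $t$ its number of triangles.
The components of $M-K$ are open balls and open solid tori.

Let $h\colon M\to[0,1]$ be a sweepout. Thus $h^{-1}(0)$ and $h^{-1}(1)$ are spines of $H_-$ and $H_+$, and the rest of $M$ is $S\times(0,1)$.
We identify each $F_s=h^{-1}(s)$, for $0<s<1$, with $S$.

\subsection{Thin position.}

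We work in the piecewise smooth category, and call $K$ \emph{generic} if the following conditions hold.
\begin{itemize}
\item The vertices lie in $h^{-1}(0)$, the edges otherwise miss the spines, and the triangles meet the spines in finitely many points.
\item Away from the spines, $h$ is Morse on the edges and triangles, with finitely many critical points, all at different heights.
\item Each local maximum or minimum of $h$ in the interior of an edge is a local maximum or minimum of $h$ on $K$.
\end{itemize}
The last condition is arranged by bending the triangles near the critical point without moving the edge.

For a regular value $s$, the set $F_s\cap K$ is the disjoint union of some \emph{circles} in the interiors of triangles and a graph $G_s$ whose edges are arcs in triangles.
As $s$ passes a critical value, either a trivial component of $F_s\cap K$ appears or disappears, or two strands are reconnected at a saddle.
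We call $s$ \emph{normal} if no arc has both ends on the same edge of $K$.
The next lemma is a version of Gabai's argument \cite{Gab}.

\begin{lemma}\label{L:thin}
After an isotopy, $K$ is generic and there are normal values $s_0<\dots<s_r$, with all critical values between $s_0$ and $s_r$, such that in each $[s_{i-1},s_i]$ the edges of $K$ have only maxima or only minima.
\end{lemma}

\begin{proof}
Choose a generic position in which the edges have the fewest critical points and, subject to this, the fewest pairs consisting of a minimum and a higher maximum.
Values near $0$ are normal, since their arcs cut off the corners of the triangles, and values near $1$ have no arcs.
So it suffices to find a normal value between any two consecutive critical values of the edges that are of opposite type.

If $s$ is regular and not normal, an outermost arc cuts off from its triangle a disk that meets the $1$--skeleton in an arc $\gamma$ whose interior misses $F_s$.
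Call the disk \emph{upper} or \emph{lower} as $\gamma$ lies above or below $F_s$.
Pushing $\gamma$ across an upper disk replaces its critical points by a single maximum just below $s$. A lower disk gives a single minimum just above $s$.

Suppose that the lower of the two critical values is a maximum. Then either move would reduce our complexity, so every regular value between them is normal.

Suppose instead that the lower one is a minimum. There is a lower disk just above it, and an upper disk just below the maximum.
No regular value between them has both. Indeed, two such disks are disjoint or share one point. In the first case the two moves together reduce the complexity. In the second, the union of the two arcs $\gamma$ can be pushed into $F_s$ and then made monotone.

So if there is no normal value, some saddle destroys the arc of a lower disk and creates the arc of an upper disk.
These two arcs share an endpoint.
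The union of the two arcs $\gamma$ then cobounds a disk in the triangle with an arc in the critical level.
Pushing across this disk makes the union monotone, a contradiction.
\end{proof}

Fix such a position. Choose one value in each component of the set of regular values, including the $s_i$, and call these finitely many values \emph{levels}.
Write $Z_s=Z(F_s\cap K)$.

\subsection{Levels without meridians.}

\begin{lemma}\label{L:range}
Either $d=O(1)$, or there are levels $a<b$ with the following properties.
\begin{enumerate}
\item For each level $s\in[a,b]$, the set $F_s-K$ contains no meridian of $H_-$ or $H_+$.
\item The set $Z_a$ lies within $O(1)$ of a single curve of $\cD_-$, and $Z_b$ lies within $O(1)$ of a single curve of $\cD_+$.
\end{enumerate}
\end{lemma}

\begin{proof}
Each $Z_s$ is nonempty. Otherwise a component of $F_s-K$ would carry $\pi_1(S)$, hence $\pi_1(M)$, while lying in a ball or solid torus.
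By Lemma \ref{L:batch}(2), the sets $Z_s$ at consecutive levels have Hausdorff distance $O(1)$.

The set $F_s-K$ contains a meridian of $H_-$ at the lowest level, and a meridian of $H_+$ at the highest.
Let $b'$ be the first level at which it contains a meridian of $H_+$, and let $a'\leqslant b'$ be the last level up to $b'$ at which it contains a meridian of $H_-$.
These meridians are disjoint from all curves of $Z_{b'}$ and $Z_{a'}$, respectively.
If at most one level lies strictly between $a'$ and $b'$, then $d=O(1)$. Otherwise let $a$ and $b$ be the first and last such levels.
\end{proof}

From now on we assume that $a$ and $b$ exist.
We use Scharlemann's no nesting lemma \cite[Lemma 2.2]{Scha}: a curve on a strongly irreducible Heegaard surface that bounds an embedded disk in $M$, transverse to the surface, also bounds a disk in one of the handlebodies.

\begin{lemma}\label{L:ample}
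Let $s\in[a,b]$ be a level.
Every circle of $F_s\cap K$ is inessential in $F_s$, as is every curve in $F_s-K$ that bounds an embedded disk transverse to $F_s$.
The graph $G_s$ is ample, and $Z_s=Z(G_s)$.
\end{lemma}

\begin{proof}
A circle can be pushed off $K$ in $F_s$, so the first statement follows from no nesting and Lemma \ref{L:range}(1). It implies $Z_s=Z(G_s)$.

Let $V$ be a component of the exterior of $K$, and compress $F_s\cap V$ in $V$ until it is incompressible.
As $\pi_1(V)$ is cyclic, the result consists of spheres, disks, and annuli.
The compressions may be made along disjoint curves of $F_s\cap V$. These bound embedded disks and so are inessential in $F_s$.
They cut $F_s\cap V$ into planar pieces with at most two essential boundary curves, and such pieces are cyclic.
Since cutting along closed curves does not change $e$, we get $e(F_s-G_s)=0$.
\end{proof}

Let $p<q$ be levels in $[a,b]$. Let $R$ be a disk with embedded interior that lies in a triangle of $K$ or has interior disjoint from $K$.
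Suppose that a collar of $\partial R$ lies in $S\times[p,q]$, and that the interior of $R$ meets $F_p\cup F_q$ transversally in closed curves.
By Lemma \ref{L:ample} these curves can be capped off in $F_p\cup F_q$, so $\partial R$ is null-homotopic in $S\times[p,q]$.

In particular, suppose that a simple cycle in $F_p$ and a simple cycle in $F_q$ are joined, edge to edge, by such disks, with adjacent disks sharing a side.
Then the two cycles are isotopic in $S$. We say that each \emph{persists} to the other level.

\subsection{Rectangles and hexagons.}

Call the intervals $[s_{i-1},s_i]$ \emph{slabs}.
The arcs of $G_{s_0},\dots,G_{s_r}$ cut each triangle into three corners, some rectangles, and one hexagon. We do not cut along circles.
A collar of the boundary of a rectangle or hexagon has all of its heights in one slab, and we say that the piece \emph{belongs} to that slab.
There are $t$ hexagons in all.

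The sides of a piece alternate between \emph{horizontal} sides, which are arcs, and \emph{vertical} sides, which lie in edges of $K$.
A rectangle is \emph{straight} if its horizontal sides are at different levels, and \emph{folded} if they are at the same level.

\section{Lower bound on $v(g,n)$.}

The lower bound is a consequence of the following combinatorial estimate.

\begin{proposition}\label{P:triangles}
If the exterior of some link in $M$ has a simplicial triangulation with $t$ triangles, then every splitting of $M$ of genus $g\geqslant2$ has distance $O(1+t/g)$.
\end{proposition}

We first cross any number of slabs that together have few hexagons, and then cross one slab with any number of hexagons.

\subsection{Few hexagons.}

\begin{lemma}\label{L:few}
Let $p=s_i<q=s_j$ lie in $[a,b]$, and suppose that $m$ hexagons belong to the slabs between them, where $3m\leqslant 2g-3$.
Then every $\alpha\in Z_p$ is within $4$ of $Z_q$.
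\end{lemma}

\begin{proof}
Cut the triangles along the arcs of $G_p$ and $G_q$ only.
The piece on the upper side of an arc of $G_p$ has its boundary in $S\times[p,q]$, so it contains no vertex of $K$.
It is a rectangle, or a hexagon containing one of the $m$ given hexagons.
Let $E$ be the set of arcs of $G_p$ for which it is a hexagon, so $|E|\leqslant 3m$.

From each vertex of $G_p$, follow the edge of $K$ into $S\times[p,q]$ until it reaches $F_q$ or returns to $F_p$.
The outcome is the same for all vertices in a component of $G_p-E$.
Let $X$ be the union of the components for which it returns.
Exchanging the ends of the returning segments, and the horizontal sides of the folded rectangles, defines an involution of $X$.
It reverses cyclic orders, because a returning segment crosses $F_p$ in opposite directions at its two ends.
The boundaries of the rectangles are null-homotopic in $S\times[p,q]$, so it is homotopic in $S$ to the inclusion.
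By Lemma \ref{L:involution}, $X$ is cyclic.

The cycle $\beta$ given by Lemma \ref{L:survivor} therefore lies outside $X$. It persists to level $q$ along straight rectangles.
\end{proof}

\subsection{Folded rectangles.}

Fix a slab $[s_{i-1},s_i]$ in which the edges of $K$ have only maxima, and let $m$ be its number of hexagons.
A vertical side in this slab is either monotone or a \emph{bridge}, with one maximum and both ends at level $s_{i-1}$.
Let $B$ be the union of the bridges and folded rectangles of the slab.
For each level $s$ in the slab, put $X_s=G_s\cap B$. Note that $X_{s_i}$ is empty.

An edge of $X_s$ is a \emph{rung} if its ends lie on one bridge, and a \emph{rail} otherwise.
A folded rectangle has either two rails or none at level $s$.
If it has rails at level $s$, then it has rails at every lower level of the slab, lying between these and its horizontal sides.
Let $X_s^\circ\subset X_s$ consist of the vertices and rails.
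Within $[a,b]$, a simple cycle of $X^\circ_s$ persists to a simple cycle of $X^\circ_{s'}$ at each lower level $s'$ of the slab.

Let $\iota$ be the involution of $X_s$ that exchanges the two vertices on each bridge and the two rails in each rectangle, and flips each rung. As before, it reverses cyclic orders.
Let $B_s\subset B$ consist of the parts of the bridges above $F_s$, together with the subdisks of the rectangles bounded by these arcs and edges of $X_s$.
Then $\iota$ is homotopic to the inclusion in $B_s$, and $B_s$ deformation retracts to a copy of $X_s^\circ/\iota$.
If $s\in[a,b]$, capping off circles in $F_s$ gives a map from $B_s$ to the handlebody $h^{-1}[s,1]\cong H_+$ that is the identity on $X_s$.

\begin{lemma}\label{L:noncyclic}
Let $s\in[a,b]$ be a level in the slab. If $X_s$ is not cyclic, then $b<s_i$ and some curve of $Z(X_s)$ is within $O(1)$ of $\cD_+$.
\end{lemma}

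\begin{proof}
We claim that $X_q$ is nontrivial for every level $q\in[s,b]$ of the slab.
Suppose that $X_q$ is trivial, so $q>s$.
Project the part of $B_s$ in $S\times[s,q]$ to $S$.
The frontier of this part in $B_s$ consists of $X_q$ and circles at levels $s$ and $q$, so the projection is null-homotopic on the frontier and extends over $B_s$.
Then $\iota$ is homotopic to the inclusion in $S$, contradicting Lemma \ref{L:involution}.
This proves the claim, and shows that $b<s_i$.

If $X_b^\circ$ is nontrivial, one of its essential cycles persists to level $s$, and we are done by Lemma \ref{L:range}(2).
Otherwise let $q\in[s,b]$ be the first level at which $X_q^\circ$ is trivial.
As $X_q^\circ$ double covers $X_q^\circ/\iota$, the fundamental group of each component of $B_q$ has finite, hence trivial, image in the free group $\pi_1(H_+)$.
By Dehn's lemma, $Z(X_q)\subset\cD_+$. This set is nonempty by the claim, so we are done if $q=s$.

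If $q>s$, let $q'$ be the preceding level. Since $X^\circ_{q'}$ is nontrivial, a pair of rails is lost between $q'$ and $q$, at a saddle joining them.
Collapse a maximal forest of $X_q^\circ$. The other edges of $X_q^\circ$ become inessential loops.
So $X^\circ_{q'}$ has an essential simple cycle $\beta$ that, after collapsing, uses only the two lost rails.
Each component of the collapsed $X_q$ has at most two vertices, so there is a curve $\mu\in Z(X_q)$ that uses at most two edges.
Both curves are closed paths of length at most four in the collapsed graph at the height of the saddle, so $i(\beta,\mu)=O(1)$.
The curve $\beta$ persists to level $s$, and $\mu\in\cD_+$.
\end{proof}

\begin{lemma}\label{L:bottom}
Suppose that $p=s_{i-1}$ lies in $[a,b]$ and that $X_p$ is nontrivial. Then $Z_p$ has diameter $O(1+m/g)$.
\end{lemma}

\begin{proof}
We first show that $X_p$ does not fill.
Suppose that a component $X$ cuts $S$ into disks.
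It is the only component whose regular neighborhood has positive genus, so $\iota(X)=X$.
There are no rungs at level $p$, so $\iota$ acts freely on $X$.
It preserves no complementary disk, since it would reflect the boundary of that disk.
So $\iota$ extends to a free involution of $S$, whose quotient is a closed surface $Y$ with $\dim H^1(Y;\mathbb Z/2)=g+1$.

The inclusion $X\to H_+$ factors up to homotopy through $X/\iota$. Hence the surjection $\pi_1(S)\to\pi_1(H_+)$ factors through $\pi_1(Y)$.
Then $H^1(Y;\mathbb Z/2)$ has a subspace of dimension $g$ on which the cup product vanishes.
Poincar\'e duality gives $2g\leqslant g+1$, which is false.

Since $X_p$ is nontrivial and does not fill, its regular neighborhood has an essential boundary curve $\omega$.
This curve meets $G_p$ only near the ends of horizontal sides of hexagons, so in at most $6m$ points.
By Lemma \ref{L:batch}, every curve of $Z_p$ is within $O(1+m/g)$ of $\omega$.
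\end{proof}

\subsection{Crossing a slab.}

The number of folded rectangles is not bounded in terms of $m$, so we replace $B$ by the frontier of a neighborhood.

The complex $B$ is an interval bundle over a graph.
Thicken it to an interval bundle $N$ over a surface, whose horizontal boundary is a regular neighborhood of $X_{s_{i-1}}$ in $F_{s_{i-1}}$.
Take $N$ so thin that $N\cap F_s$ is a regular neighborhood of $B\cap F_s$ at each level $s$ of the slab.
The vertical boundary of $N$ is a union of annuli.
It meets $K$ in one arc for each side of a hexagon that is a bridge, and we take this arc parallel to the bridge, with a single maximum.
These arcs cut the vertical boundary into at most $3m$ disks, called \emph{strips}, and some annuli disjoint from $K$.

A \emph{tile} is a strip, a straight rectangle of the slab, or a hexagon of the slab with $N$ removed.
Let $L_s$ be the graph formed by the arcs in which $F_s$ meets the tiles.

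\begin{lemma}\label{L:switch}
Let $s\in[a,b]$ be a level in the slab at which $X_s$ is cyclic.
Then $L_s$ is ample, and $Z(L_s)$ and $Z_s$ have Hausdorff distance $O(1+m/g)$.
\end{lemma}

\begin{proof}
Let $\widehat L_s$ be obtained from $F_s\cap K$ by deleting the part in $N\cap F_s$ and adding the boundary of $N\cap F_s$.
It is the disjoint union of $L_s$ and some closed curves.
Each of its complementary regions lies in $N\cap F_s$ or in $F_s-K$, and so is cyclic.
Hence $e(F_s-L_s)=0$.

Deleting from $G_s\cup L_s$ the at most $6m$ arcs in strips leaves $G_s$.
Deleting instead the at most $6m$ short edges that join $X_s$ to the boundary of $N\cap F_s$ leaves the disjoint union of $L_s$ and $X_s$.
Now apply Lemma \ref{L:batch}(1), noting that a cycle of $X_s$ is disjoint from every cycle of $L_s$.
\end{proof}

\begin{lemma}\label{L:track}
Let $p\leqslant q$ be levels of the slab in $[a,b]$, and suppose that $X_s$ is cyclic at every level $s\in[p,q]$.
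Then $Z(L_p)$ and $Z(L_q)$ have Hausdorff distance $O(1+m/g)$.
\end{lemma}

\begin{proof}
The vertical sides of a tile consist of at most six monotone arcs.
\emph{Label} each edge of $L_s$ by its tile and the pair of monotone arcs that it joins.
If a label occurs at two levels, the two edges cut off a disk in the tile with monotone vertical sides, so the label occurs at all levels in between.
These disks also show that a simple cycle of $L_s$ persists to $L_{s'}$ whenever all of its labels occur at $s'$.
A straight rectangle has one label, which occurs at every level. There are at most $4m$ other tiles, and so at most $60m$ other labels.

At consecutive levels, the graphs $\widehat L_s$ differ by trivial components, or agree outside a disk about a saddle that each meets in at most four arcs.
By Lemma \ref{L:batch}(2), the sets $Z(L_s)$ at consecutive levels have Hausdorff distance $O(1)$.

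Start with a curve at either end of $[p,q]$ and move toward the other end in rounds.
From the current level $s$, go to the farthest level $s'$ at which at most $2g-3$ of the labels of $L_s$ are missing.
By Lemma \ref{L:survivor}, the current curve is within $4$ of a curve that persists to $s'$.
If $s'$ is not the end, advance one more level, at cost $O(1)$.
At least $2g-2$ labels have then disappeared during the round, and they never return.
So there are at most $1+60m/(2g-2)$ rounds.
\end{proof}

\begin{lemma}\label{L:slab}
Let the slab meet $[a,b]$ in $[p,q]$, where $p<q$.
\begin{enumerate}
\item If $q<b$, then $Z_p$ and $Z_q$ have Hausdorff distance $O(1+m/g)$.
\item If $q=b$, then every curve of $Z_p$ is within $O(1+m/g)$ of $\cD_+$.
\end{enumerate}
For a slab with only minima, the conclusion of \textup{(1)} holds if $p>a$, and every curve of $Z_q$ is within $O(1+m/g)$ of $\cD_-$ if $p=a$.
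\end{lemma}

\begin{proof}
If $X_s$ is cyclic at all levels of $[p,q]$, both statements follow from Lemmas \ref{L:switch}, \ref{L:track}, and \ref{L:range}(2).
Otherwise let $s$ be the first level of $[p,q]$ at which it is not cyclic.
By Lemma \ref{L:noncyclic} we have $q=b$, and some $\beta\in Z(X_s)$ is within $O(1)$ of $\cD_+$.

Suppose that $s=p$. Then $Z_p$ contains $\beta$ and has diameter $O(1+m/g)$, by Lemma \ref{L:range}(2) if $p=a$, and by Lemma \ref{L:bottom} if $p=s_{i-1}$.

Suppose that $s>p$, and let $s'$ be the preceding level.
By Lemmas \ref{L:switch} and \ref{L:track}, any curve of $Z_p$ is within $O(1+m/g)$ of some $\alpha\in Z(L_{s'})$.
As $\alpha$ misses $B$, the curves $\alpha$ and $\beta$ meet only in a disk about the saddle between $s'$ and $s$, where they consist of at most four and two arcs.
So $i(\alpha,\beta)\leqslant 8$, and (2) follows.

The arguments for a slab with only minima are the same, with up and down exchanged.
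\end{proof}

\begin{proof}[Proof of Proposition \ref{P:triangles}]
We may assume that $d\geqslant 3$ and that $a$ and $b$ exist.
If $[a,b]$ lies in one slab, Lemmas \ref{L:slab} and \ref{L:range}(2) give the result.
Otherwise let $p\leqslant q$ be the first and last of the $s_i$ in $(a,b)$.
By the same lemmas, every curve of $Z_p$ is within $O(1+t/g)$ of $\cD_-$, and every curve of $Z_q$ is within $O(1+t/g)$ of $\cD_+$.

We carry a curve from $Z_p$ to $Z_q$ in rounds.
In each round, cross as many slabs as Lemma \ref{L:few} allows and then, unless $q$ has been reached, cross one more using Lemma \ref{L:slab}.
A round whose slabs have $m$ hexagons moves the curve $O(1+m/g)$.
Every round but the last has $3m\geqslant 2g-2\geqslant g$, so there are at most $1+3t/g$ rounds.
The total distance is $O(1+t/g)$.
\end{proof}

\section{Upper bound on $v(g,n)$.}

For $g\geqslant 4$, we use the following objects from Section 4 of \cite{GHKL}.
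There are multicurves $A$ and $A'$, with $3g-3$ and $g-1$ components. Each component of $A$ meets $A'$ twice, and each component of $A'$ meets $A$ six times.
Let $\Omega$ be the set of all these components.
Smoothing $A\cup A'$ gives a maximal birecurrent train track $\tau$, with polyhedron of measures $P_\tau$.
There is a pseudo-Anosov map $\phi_g$, the product of four Dehn twists about curves of $\Omega$ and a rotation $\rho$ of order $g-1$ preserving $\Omega$, such that
\begin{equation}\label{E:nest}
\phi_g^{2g-1}(P_\tau)\subset\interior(P_\tau).
\end{equation}
Note that $A$ is a pants decomposition, and that $A'$ crosses each pair of pants in three \emph{seams}, that is, arcs joining distinct boundary components.

\subsection{Volume and twists.}

\begin{lemma}\label{L:volume}
Let $f$ be a product of $k$ powers of Dehn twists about curves of $\Omega$, and let $H$ be the handlebody in which $A$ bounds disks.
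If $H\cup_f H$ or the mapping torus $M_f$ is hyperbolic, then its volume is $O(g+k)$.
\end{lemma}

\begin{proof}
The manifold is obtained from the double of $H$, or from $S\times S^1$, by Dehn surgery on a link of $k$ curves of $\Omega$, placed at distinct heights in a copy of $S\times[0,1]$.
The graph $A\cup A'$ cuts $S$ into $4g-4$ hexagons.
Give $S\times[0,1]$ the product cell structure and, at the height of each link component, add the boundedly many hexagons that meet it.
Complete each copy of $H$ with $3g-3$ disks and $2g-2$ balls.
There are $O(g+k)$ edges, each of bounded valence, and the link is a subcomplex.
Subdividing, we triangulate its exterior with $O(g+k)$ tetrahedra.
Simplicial volume does not increase under Dehn filling and is proportional to hyperbolic volume \cite[Chapter 6]{Thu}.
\end{proof}

We need two results on distance. Let $\cD$ be the set of meridians of a handlebody $H$.
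Yoshizawa \cite{Yos} proved that, if $d_\cC(\gamma,\cD)\geqslant 2$, then gluing two copies of $H$ by a high power of the twist $T_\gamma$ gives a splitting of distance $2d_\cC(\gamma,\cD)-2$.
Abrams and Schleimer \cite{AS} proved that, if neither lamination of a pseudo-Anosov map $f$ is a projective limit of curves of $\cD$, then
\begin{equation}\label{E:AS}
\lim_{j\to\infty}\frac{d_\cC(\cD,f^j\cD)}{j}=\ell_\cC(f).
\end{equation}

\begin{proposition}\label{P:examples}
For all $g\geqslant2$ and $n\geqslant 3$ we have $v(g,n)=O(gn)$.
\end{proposition}

\begin{proof}
For $g=2$ and $g=3$, fix a map $f$ satisfying \eqref{E:AS}. We have $\ell_\cC(f)>0$ by \cite{MM}, and $H\cup_{f^j}H$ has a triangulation whose size is linear in $j$. This proves the bound in these two genera.

Let $g\geqslant 4$, let $H$ be as in Lemma \ref{L:volume}, and put $\psi=\phi_g^{2g-1}$.
A curve in $\interior(P_\tau)$ has a representative that is a union of seams.
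By an outermost arc argument, a meridian that meets $A$ has an arc in some pair of pants with both ends on one boundary component.
So $\cD$ misses $\interior(P_\tau)$.

By Observation 4.1 of \cite{MM}, a curve disjoint from a curve of $\interior(P_\tau)$ lies in $P_\tau$.
With \eqref{E:nest}, this shows that a neighbor of a curve in $\psi^{j+1}(P_\tau)$ lies in $\psi^j(P_\tau)$.
Let $\gamma$ be the image of a curve of $\Omega$ under $\psi^{n+1}$.
Every curve within $n$ of $\gamma$ then lies in $\psi(P_\tau)\subset\interior(P_\tau)$, so $d_\cC(\gamma,\cD)>n$.
For large $k$, the splitting with gluing map $T_\gamma^k$ has distance at least $2n$, and the manifold is hyperbolic.

Since $\rho$ preserves $\Omega$, we can write $\gamma=w(x)$, where $x\in\Omega$ and $w$ is a product of $4(2g-1)(n+1)$ twists about curves of $\Omega$.
Then $T_\gamma^k=wT_x^kw^{-1}$, and the volume is $O(gn)$ by Lemma \ref{L:volume}.
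\end{proof}

\subsection{The main theorem.}

\begin{proof}[Proof of Theorem \ref{T:main}]
By a theorem of J{\o}rgensen and Thurston, proved in detail by Kobayashi and Rieck \cite{KR}, the manifold $M$ contains a link whose exterior can be triangulated with $O(\vol(M))$ tetrahedra.
Two barycentric subdivisions make the triangulation simplicial, and Proposition \ref{P:triangles} gives $d\leqslant C(1+\vol(M)/g)$.
For $n\geqslant 2C$ it follows that $v(g,n)\geqslant gn/(2C)$.
The matching upper bound is Proposition \ref{P:examples}.
\end{proof}

\subsection{Mapping tori.}

\begin{proposition}\label{P:tori}
As $f$ ranges over the pseudo-Anosov maps of the closed surface of genus $g\geqslant2$,
\[
\sup_f\frac{\ell_\cC(f)}{\vol(M_f)}\asymp\frac1g .
\]
\end{proposition}

\begin{proof}
The set of limits of meridians of a handlebody is nowhere dense in the space of projective measured laminations \cite{Mas}.
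Moving it by a high power of a suitable pseudo-Anosov map, we identify $S$ with the boundary of a handlebody $H$ so that \eqref{E:AS} holds for $f$.
Then $M_j=H\cup_{f^j}H$ is hyperbolic for large $j$.

Let $z$ be the boundary of a relative fundamental cycle of $H$.
By Bertolotti and Frigerio \cite{BF}, the cycle $f^j_*z-z$ bounds a real chain in $S$ of $\ell^1$--norm $j\|M_f\|+o(j)$, where $\|\cdot\|$ is simplicial volume.
Adding the two relative cycles gives a fundamental cycle of $M_j$, so $\vol(M_j)\leqslant j\,\vol(M_f)+o(j)$.
Applying Theorem \ref{T:main} to $M_j$, dividing by $j$, and letting $j\to\infty$ gives $\ell_\cC(f)\leqslant C\,\vol(M_f)/g$.

For the other inequality we may assume that $g\geqslant4$.
The nesting \eqref{E:nest} gives $\ell_\cC(\phi_g)\geqslant 1/(2g-1)$, as shown in \cite{GHKL}.
The map $\phi_g^{g-1}$ is a product of $4(g-1)$ twists about curves of $\Omega$, and its mapping torus covers $M_{\phi_g}$ with degree $g-1$.
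So $\vol(M_{\phi_g})=O(1)$ by Lemma \ref{L:volume}.
\end{proof}

\subsection{Cheeger constants.}

\begin{proposition}\label{P:cheeger}
If a closed orientable hyperbolic $3$--manifold has Cheeger constant $\eta$, then each of its Heegaard splittings has distance $O(1+1/\eta)$.
In particular, one constant bounds the distances of all splittings of all closed orientable congruence arithmetic hyperbolic $3$--manifolds.
\end{proposition}

\begin{proof}
Lackenby \cite{Lac} showed that a splitting of genus $g$ forces $\eta\,\vol(M)\leqslant 8\pi(g-1)$, and the first statement follows from Theorem \ref{T:main}.
For congruence manifolds, the first positive eigenvalue of the Laplacian has an absolute lower bound \cite{BSa}. By Buser's inequality \cite{Bus}, so does $\eta$.
\end{proof}

\end{document}
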